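\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Fact}[Thm]{Fact}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\g}[1]{{\mathfrak #1}}
\newcommand{\m}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\rd}{\,{\rm d}}
\DeclareMathOperator{\dep}{dep}
\def\al{\alpha}\def\be{\beta}\def\de{\delta}\def\eps{\varepsilon}
\def\la{\lambda}\def\La{\Lambda}\def\si{\sigma}\def\ph{\varphi}
\def\ra{\rightarrow}
\def\bq{\begin{quotation}}\def\eq{\end{quotation}}

\begin{document}
\title{Positive harmonic functions\\ on nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
On a nilpotent group, an extremal positive harmonic function with at most exponential growth is a character, unless its trajectories follow the boundary of the cone spanned by the support of the measure. This extends Benoist's classification from the Heisenberg group to all finitely generated nilpotent groups, up to two kinds of exceptions which both occur. It also proves Margulis' theorem for singular measures on nilpotent Lie groups.
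\end{abstract}

{\footnotesize \tableofcontents}

\section{Introduction}

A theorem of Margulis says that the extremal positive harmonic functions on a nilpotent group are characters. Its proof rests on the Harnack inequality. This inequality fails in two natural situations: when the support of the measure does not generate the group as a semigroup, and when the measure is singular. In this paper we prove one result (Theorem \ref{thmain}) which applies to both situations, in any nilpotency step.

\subsection{Finitely generated nilpotent groups}
\bq
In this section $G$ is a finitely generated nilpotent group and $\mu=\sum_{s\in S}\mu_s\de_s$ is a positive measure with finite support $S$.
\eq

\subsubsection{Characters and induced functions}
A function $h$ on $G$ is {\it $\mu$-harmonic} if $h=P_\mu h$, where $P_\mu h(g):=\sum_s\mu_s\,h(sg)$. It is {\it positive} if $h\geq 0$ and $h\neq 0$. Such a function is {\it extremal} if every harmonic function between $0$ and $h$ is a multiple of $h$. A {\it character} is a continuous morphism $\chi:G\ra\m R_{>0}$. It is harmonic when $\mu(\chi)=1$.

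Let $S_0\subset S$, let $G_0$ be the group generated by $S_0$, and let $\chi_0$ be a character of $G_0$ which is harmonic for the restriction of $\mu$ to $S_0$. The increasing limit
$$
h_{S_0,\chi_0}:=\lim_{n\ra\infty}P_\mu^n(\chi_0{\bf 1}_{G_0}),
$$
when finite, is $\mu$-harmonic. We call {\it induced} the positive multiples of its right translates. When $S$ generates $G$, these include the harmonic characters.

When $S$ generates $G$ as a semigroup, every extremal function is proportional to a character, by Margulis \cite{Ma}. Benoist \cite{B1,B2} removed this assumption for the Heisenberg group $H_3(\m Z)$: on this group every extremal function is induced, and the partition functions are examples. He also found a nilpotent group of rank $4$ on which this statement is false. The related problem of describing central measures is studied in \cite{VM}.

\subsubsection{Trajectories}
The {\it trajectories} of $h$ starting from $g$ are the random sequences $(s_1,s_2,\ldots)$ in $S$ for which the initial word $(s_1,\ldots,s_n)$ has weight $\mu_{s_1}\cdots\mu_{s_n}h(s_n\cdots s_1g)$. A letter is {\it recurrent} in a sequence if it occurs infinitely often. The sequence is {\it lacunary} if, for every $k\geq1$, the set of integers $i$ such that $s_{i+1},\ldots,s_{i+k}$ contains all the recurrent letters has density zero.

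For instance, with two letters $a$, $b$ as in \cite{B1}, a sequence is lacunary when its corners $ab$ are infinite in number and have density zero. The trajectories of an induced function end with independent letters of law $\chi_0\,\mu|_{S_0}$, so they are not lacunary.

\subsubsection{The extension of Benoist's theorem}
We write $|g|$ for the word length of $g$.

\begin{Thm}\label{thdis}
Let $\mu$ be a finitely supported positive measure on a finitely generated nilpotent group $G$. Let $h$ be an extremal positive $\mu$-harmonic function such that $h(g)=O(e^{A|g|})$ for some $A>0$. Then\\
- either $h$ is induced,\\
- or almost every trajectory of $h$ is lacunary.
\end{Thm}

Thus Benoist's classification can fail in only two ways: through superexponential growth or through lacunarity. Each of them occurs without the other in step three (Sections \ref{secosc} and \ref{seclac}). We do not classify these exceptional functions, and we do not reprove that they are absent on $H_3(\m Z)$.

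\subsection{Singular measures}
\bq
Now $G$ is a locally compact group and $\mu$ is a non-zero positive measure on $G$ with support $S$. All our groups are second countable and compactly generated.
\eq

\subsubsection{Deny's theorem}
A positive Radon measure $\nu$ on $G$ is {\it $\mu$-harmonic} if
$$
\textstyle \nu(X)=\int_G\nu(sX)\rd\mu(s)\quad\mbox{for every Borel set $X\subset G$.}
$$
For $\nu=h(g)\rd g$, this is the equation $h(g)=\int h(sg)\rd\mu(s)$. We say that $\mu$ is {\it adapted} if $S$ generates a dense subgroup, and {\it irreducible} if $S$ generates a dense subsemigroup. It has {\it all exponential moments} if $\int e^{t|s|}\rd\mu(s)<\infty$ for all $t$, for instance if $S$ is compact.

\begin{Fact}\label{facdeny}{\bf (Choquet, Deny \cite{CD,De})}
If $G$ is abelian and $\mu$ is adapted, every extremal $\mu$-harmonic measure is proportional to $\chi(g)\rd g$ for a harmonic character $\chi$.
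\end{Fact}

Here $\mu$ may be singular. To our knowledge, the extensions of this fact to nilpotent groups \cite{Ma,CG,CH} all need some regularity of $\mu$, such as a density. For singular measures, the {\it bounded} harmonic functions were shown to be constant by Guivarc'h \cite{Gu}, in step two or under a moment condition. B\'enard and Frisch \cite{BF} recently showed that this can fail in step three.

The difficulty with positive solutions is the one met in \cite{B1}. Three elements of $H_3(\m R)$ may generate a dense semigroup while their images in $\m R^2$ are independent over $\m Q$. The walk is then irreducible, but no non-empty word is central, and there is no obvious way to compare $\nu$ with its central translates.

\subsubsection{Margulis' theorem without density}
We say that $G$ is {\it of nilpotent type} if it is nilpotent, or if it is a connected Lie group which has a compact normal subgroup with nilpotent quotient.

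\begin{Thm}\label{thirr}
Let $G$ be of nilpotent type and let $\mu$ be irreducible with all exponential moments. Then every $\mu$-harmonic measure is an integral of measures $\chi(g)\rd g$, where $\chi$ runs over the harmonic characters.
\end{Thm}

There is no growth assumption in this theorem. It gives the following description of stationary Radon measures.

\begin{Cor}\label{corsta}
Let $G$ and $\mu$ be as in Theorem \ref{thirr}, and let $G$ act continuously on a second countable locally compact space. If $\si$ is extremal among the positive Radon measures with $\mu*\si=\si$, there is a character $\chi$ such that $g_*\si=\chi(g)\,\si$ for all $g$ in $G$.
\end{Cor}

The theorems of Deny and of Margulis need no moment condition. In contrast, {\it on $H_3(\m R)$ no single exponential moment is enough} for Theorem \ref{thirr} (Proposition \ref{promom}). The assumption on the group is also the right one.

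\begin{Thm}\label{thlie}
A connected Lie group satisfies the conclusion of Theorem \ref{thirr} for all compactly supported irreducible measures if and only if it has a compact normal subgroup with nilpotent quotient.
\end{Thm}

\subsection{Main result and strategy}
\bq
Theorems \ref{thdis} and \ref{thirr} are consequences of one dichotomy.
\eq

Let $V$ be the dual of the space of continuous morphisms $G\ra\m R$, and let $\pi:G\ra V$ be the natural morphism. Let $\mc C\subset V$ be the closed convex cone spanned by $\pi(S)$. The {\it depth} $\dep(v)$ of a vector $v\in\mc C$ is its distance to $V\smallsetminus\mc C$. It is infinite when $\mc C=V$. A sequence $(s_i)$ in $S$ is {\it tangential} if, for all $k\geq1$ and $\tau>0$, the set
\begin{equation}\label{eqtan}
\{\,i\geq0\mid \dep\pi(s_{i+k}\cdots s_{i+1})\geq\tau\,\}
\end{equation}
has density zero. A measure $\nu$ has {\it at most exponential growth} if the function $\psi_A(g):=e^{-A|g|}$ is $\nu$-integrable for some $A>0$. The trajectories of a harmonic measure are defined as in the discrete case, see Section \ref{sectra}.

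\begin{Thm}\label{thmain}
Let $G$ be of nilpotent type and let $\mu$ be adapted with all exponential moments. Let $\nu$ be an extremal $\mu$-harmonic measure with at most exponential growth. Then\\
- either $\nu$ is proportional to $\chi(g)\rd g$ for a harmonic character $\chi$,\\
- or almost every trajectory of $\nu$ is tangential.
\end{Thm}

In particular, examples such as the partition functions of \cite{B1} require that $\mu$ has some mass on the boundary of the cone.

\begin{Cor}\label{corbou}
Assume moreover that $\mu(\pi^{-1}(\partial\mc C))=0$. Then every $\mu$-harmonic measure with at most exponential growth is an integral of measures $\chi(g)\rd g$ with $\chi$ a harmonic character.
\end{Cor}

As in \cite{B1}, the goal is to show that $\nu$ is invariant under a central subgroup. In \cite{B1} this comes from a ratio limit theorem, proved by exchanging letters. We use an operator estimate instead. We cut the trajectories into blocks of length $\ell$, and we label each block by its approximate image in $V$. Take a test function which oscillates along the center. A block whose label is inside the cone acts on it with a norm which is exponentially small, compared with the mass of suitable words, possibly of another length, with nearly the same label (Proposition \ref{problo}). Replacing each block by such a word moves the point reached at time $n$ by at most $\eps n$ (Lemma \ref{lemgeo}). By the growth assumption this costs only a factor $e^{O(\eps n)}$. The gain beats the cost, and $\nu$ vanishes on the test function (Proposition \ref{provan}).

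Chapters \ref{chtra} and \ref{chblo} contain the estimates on trajectories and on blocks. Theorem \ref{thmain} is proved in Chapter \ref{chproof} and its consequences in Chapter \ref{chcon}. Chapter \ref{chex} contains the counterexamples.

\section{Trajectories}\label{chtra}

In Chapters \ref{chtra} to \ref{chproof}, the group $G$ and the measure $\mu$ are as in Theorem \ref{thmain}. In this chapter we show that a non-tangential trajectory has many blocks pointing inside the cone (Lemma \ref{lemgood}).

\subsection{Two classical facts}
\bq
We fix the notation and recall the results on the geometry of $G$ and on integral representations that we use.
\eq

The word length is taken with respect to a compact symmetric generating neighborhood of $e$, and $B(t):=\{g\mid |g|\leq t\}$. We choose a Euclidean norm on $V$ such that $\|\pi(g)\|\leq|g|$. We set $M(t):=\int e^{t|s|}\rd\mu(s)$. For a function $\psi$ and a finite measure $\be$ on $G$, we write
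$$
\textstyle (x\cdot\psi)(g):=\psi(x^{-1}g)\quad{\rm and}\quad \be*\psi:=\int x\cdot\psi\rd\be(x).
$$
Thus $\nu$ is harmonic if and only if $\nu(\mu*\psi)=\nu(\psi)$ for all $\psi\geq0$.

\begin{Fact}\label{facgeo}{\bf (Malcev, Guivarc'h)}
The group $G$ is unimodular. It has a proper morphism $j$, with cocompact image, to a simply connected nilpotent Lie group. Write its Lie algebra as $\g n=\g m_1\oplus\cdots\oplus\g m_r$, where $\g m_k\oplus\cdots\oplus\g m_r$ is the $k^{\rm th}$ term of the lower central series, and set $\log g:=\log j(g)$. Then $V$ can be identified with $\g m_1$ and $\pi(g)$ with the component $(\log g)_1$, and one has
$$
1+|g|\;\asymp\;1+\max_k\|(\log g)_k\|^{1/k}.
$$
\end{Fact}

See \cite{Lo} and \cite[Ch. II]{Ra} for the morphism $j$, and \cite{Gu} for the estimate.

Let $\mc H_A$ be the cone of harmonic measures $\nu$ with $\nu(\psi_A)<\infty$, and let $\mc E_A$ be the set of the extremal ones with $\nu(\psi_A)=1$.

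\begin{Fact}\label{faccho}{\bf (Choquet)}
Every $\nu\in\mc H_A$ is the integral of a unique finite positive measure on $\mc E_A$.
\end{Fact}

Here is why the theorem of Choquet and Meyer \cite[\S 10]{Ph} applies. We may replace $\psi_A$ by a comparable continuous function. For $\ph\in C_c(G)$, the function $\mu*\ph$ is $o(\psi_A)$ at infinity. Hence the set $\{\nu\in\mc H_A\mid\nu(\psi_A)\leq1\}$ is compact and metrizable for the vague topology. It is a base of the cone $\mc H_A\times\m R_+$. This cone is a lattice: iterating the harmonicity operator on $\max(\nu,\nu')$ gives a sequence which increases to the least harmonic majorant of $\nu$ and $\nu'$.

\subsection{The law of the trajectories}\label{sectra}
\bq
We check a zero-one law and we bound the size of the steps.
\eq

Let $\nu$ be harmonic and let $\psi\geq0$ be $\nu$-integrable. By harmonicity, the measures
$$
\nu((s_n\cdots s_1)\cdot\psi)\rd\mu(s_1)\cdots{\rm d}\mu(s_n)
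$$
are the marginals of a measure $Q_\psi$ on $S^{\m N}$, of mass $\nu(\psi)$. This is Doob's transform of the walk. For a Borel set $W\subset S^{\m N}$, the map $\psi\mapsto Q_\psi(W)$ is linear and bounded by $\nu(\psi)$, so it is given by a measure $\nu_W\leq\nu$. We say that {\it almost every trajectory} of $\nu$ is in $W$ if $\nu_W=\nu$. It is enough to test this on one everywhere positive function $\psi$.

Given $\ell\geq1$, the {\it blocks} of a trajectory are the products
$$
x_i:=s_{i\ell}\cdots s_{(i-1)\ell+1}\,,\qquad i\geq1 .
$$

\begin{Lem}\label{lemtra}
Let $\nu\in\mc H_A$.\\
$a)$ If $\nu$ is extremal and $W$ is shift-invariant, then $\nu_W=0$ or $\nu_W=\nu$.\\
$b)$ There is $R\geq1$ such that, almost surely, $\sum_{i\leq n}|s_i|\leq Rn$ for $n$ large.\\
$c)$ Let $\eta>0$. If $\ell$ is large enough then, almost surely, for $m$ large,
$$
\textstyle\sum_{i\leq m}|x_i|\,{\bf 1}_{\{|x_i|>\ell^2\}}\;\leq\;\eta\,\ell m .
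$$
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lemtra}]
$a)$ The image of $Q_\psi$ under the shift is $Q_{\mu*\psi}$. Hence $\nu_W$ is harmonic and $\nu_W=\al\nu$. It follows that $Q_\psi(W\cap W')=\al\,Q_\psi(W')$ for every set $W'$ which depends on finitely many coordinates. Therefore ${\bf 1}_W=\al$ almost everywhere.

$b)$ One has
\begin{equation}\label{eqdom}
\nu(x\cdot\psi_A)\leq e^{A|x|}\,\nu(\psi_A).
\end{equation}
Hence the event $\sum_{i\leq n}|s_i|>Rn$ has $Q_{\psi_A}$-measure $O(e^{-Rn}M(A+1)^n)$. This is summable if $R$ is large.

$c)$ Choose $t>0$ with $e^{t\eta}>1+M(A)$. For $\ell$ large, one has
$$
\textstyle\int e^{A|x|+t|x|{\bf 1}_{\{|x|>\ell^2\}}}\rd\mu^{*\ell}(x)\leq M(A)^\ell+e^{-\ell^2}M(A+t+1)^\ell\leq(1+M(A))^\ell .
$$
By \eqref{eqdom}, the inequality at rank $m$ fails on a set of measure $O(e^{-t\eta\ell m}(1+M(A))^{\ell m})$, which is summable in $m$.
\end{proof}

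\subsection{Non-tangential trajectories}
\bq
We denote by $\mc P$ the closed convex hull of $\pi(S)$, and by $\mc C^\circ$ the interior of $\mc C$.
\eq

\begin{Lem}\label{lemgood}
Let $\nu\in\mc E_A$, and assume that its trajectories are not almost all tangential. There exist $\de>0$ and a compact set $U\subset\mc P\cap\mc C^\circ$ with the following property. For every large $\ell$, almost surely, there are infinitely many $m$ for which at least $\de m$ of the vectors $\pi(x_1)/\ell,\ldots,\pi(x_m)/\ell$ belong to $U$.
\end{Lem}

The point is that $\de$ and $U$ do not depend on $\ell$.

\begin{proof}[Proof of Lemma \ref{lemgood}]
By Lemma \ref{lemtra}.$a$, there are $k$, $\tau$, $\de$ such that the set \eqref{eqtan} almost surely has upper density greater than $4\de$. Let $\ell\geq k/\de$. For infinitely many $m$, this set has at least $4\de\ell m$ elements in $[0,\ell m)$. Then at least $2\de m$ of the first $m$ intervals $[(i-1)\ell,i\ell)$ contain at least $2\de\ell$ of these elements.

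Each of the corresponding blocks contains at least $\de\ell$ subwords of length $k$ and depth at least $\tau$, hence at least $\de\ell/k$ disjoint ones. The depth is homogeneous and superadditive on $\mc C$, so that $\dep(\pi(x_i)/\ell)\geq\tau\de/k$. By Lemma \ref{lemtra}.$b$, for $m$ large, at most $\de m$ of the first $m$ blocks satisfy $\|\pi(x_i)/\ell\|>R/\de$. We take $U:=\{u\in\mc P\mid\dep u\geq\tau\de/k,\ \|u\|\leq R/\de\}$.
\end{proof}

\section{Blocks}\label{chblo}

The main result of this chapter is the block estimate (Proposition \ref{problo}). The measure $\nu$ plays no role here.

\subsection{Changing the blocks}
\bq
Up to a small linear error, a long product depends only on the images in $V$ of its blocks.
\eq

\begin{Lem}\label{lemgeo}
For all $R\geq1$ and $\eps>0$, there is $\eta\in(0,1]$ such that the following holds for $n$ large. Let $x_1,\ldots,x_m,y_1,\ldots,y_m\in G$ and $e_i:=x_i^{-1}y_i$. If
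\begin{equation}\label{eqgeo}
\sum_i|x_i|\leq Rn\qquad{\it and}\qquad\sum_i\Big(\frac{\|\pi(e_i)\|}{n}+\frac{(1+|e_i|)^2}{n^2}\Big)\leq\eta,
\end{equation}
then $|(x_m\cdots x_1)^{-1}y_m\cdots y_1|\leq\eps n$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lemgeo}]
We use the norms $\|X\|_n:=\sum_kn^{-k}\|X_k\|$ on $\g n$. The constants $C$ below depend only on $G$ and $R$. One has $\|[X,Y]\|_n\leq C\|X\|_n\|Y\|_n$. Hence, by the Campbell--Hausdorff formula,
\begin{equation}\label{eqbch}
\|\log(e^Xe^Y)\|_n\leq\|X\|_n+C\|Y\|_n\quad\mbox{when $\|X\|_n,\|Y\|_n\leq1$.}
\end{equation}
The element to be bounded is $g=e'_m\cdots e'_1$, where $e'_i:=p_i^{-1}e_ip_i$ and $p_i:=x_{i-1}\cdots x_1$. By Fact \ref{facgeo} one has $\|\log p_i\|_n\leq C$, so the operators ${\rm Ad}\,j(p_i)^{-1}$ are uniformly bounded for $\|\cdot\|_n$. Since $1+|e_i|\leq n$, Fact \ref{facgeo} gives
$$
\|\log e'_i\|_n\leq C\big(\|\pi(e_i)\|/n+(1+|e_i|)^2/n^2\big).
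$$
For $\eta$ small, an induction using \eqref{eqbch} gives $\|\log g\|_n\leq C\eta$. Therefore $|g|\leq C(1+\eta^{1/r}n)$.
\end{proof}

\subsection{Subspaces with a gap}
\bq
We introduce the test functions on which $\nu$ will vanish.
\eq

\begin{Def}
A closed left-invariant subspace $E\subset L^2(G)$ {\it has a gap} if, for every dense subgroup $\Gamma$ of $G$, there exist $c_1,\ldots,c_p\in[\Gamma,\Gamma]$ and $\al>0$ such that
\begin{equation}\label{eqgap}
\textstyle\sum_i\|c_i\cdot\ph-\ph\|_2^2\geq\al\|\ph\|_2^2\quad\mbox{for all $\ph\in E$.}
\end{equation}
\end{Def}

We write $\|\be\|$ for the total variation of a measure $\be$, and $\|\be\|_E\leq\|\be\|$ for the norm of the operator $\ph\mapsto\be*\ph$ on $E$. For $\theta\in V^*$, we introduce Cram\'er's tilted probability measure $\mu_\theta$ and its drift $u_\theta$:
$$
\textstyle\La(\theta):=\int e^{\theta\circ\pi}\rd\mu,\qquad\mu_\theta:=\La(\theta)^{-1}e^{\theta\circ\pi}\mu,\qquad u_\theta:=\int\pi\rd\mu_\theta=\nabla\log\La(\theta).
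$$

\begin{Lem}\label{lemgap}
Assume that $E$ has a gap, and let $\Theta\subset V^*$ be compact. There is $c>0$ such that $\|e^{i\xi\circ\pi}\mu_\theta^{*\ell}\|_E=O(e^{-2c\ell})$, uniformly for $\theta\in\Theta$ and $\xi\in V^*$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lemgap}]
This is the usual argument with almost invariant vectors. Let $\rho$ be the Hilbert sum of the unitary representations $e^{i\xi\circ\pi}\otimes E$, for $\xi\in V^*$. We must bound $\|\rho(\mu_\theta)^\ell\|$. Since $\theta\mapsto\rho(\mu_\theta)$ is norm continuous, it suffices to show that each $\rho(\mu_\theta)$ has spectral radius less than $1$.

If not, there are unit vectors $w_k$ and a number $\zeta$ of modulus $1$ such that $\rho(\mu_\theta)w_k-\zeta w_k\ra0$. Expanding the square, one gets $\int\|\rho(s)w_k-\zeta w_k\|^2\rd\mu_\theta(s)\ra0$. Along a subsequence, the integrand tends to $0$ almost everywhere. The elements $s$ for which $\rho(s)w_k-\zeta_sw_k\ra0$ for some number $\zeta_s$ form a subgroup $\Gamma$. It is dense since $\mu$ is adapted. The morphism $s\mapsto\zeta_s$ is trivial on $[\Gamma,\Gamma]$. But $\pi$ vanishes on $[\Gamma,\Gamma]$, so \eqref{eqgap} holds in $\rho$. This is a contradiction.
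\end{proof}

\subsection{Choosing the tilt}
\bq
A vector of $\mc P\cap\mc C^\circ$ may lie on the boundary of $\mc P$, and then it is not a drift. We reach it by changing the length of the words.
\eq

\begin{Lem}\label{lemtilt}
Let $U\subset\mc P\cap\mc C^\circ$ be compact. There is a compact subset of $V^*\times(0,\infty)$ which contains, for each $u\in U$, a pair $(\theta,t)$ such that
$$
u=t\,u_\theta\qquad{\it and}\qquad\La(\theta)^t\geq\La(\theta).
$$
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lemtilt}]
Let $\mc P^\circ$ be the relative interior of $\mc P$. The map $\theta\mapsto u_\theta$ has image $\mc P^\circ$ and has a continuous section \cite[Thm 9.2]{BN}. Since $\pi(S)$ spans $V$, one has $\mc C^\circ=\m R_{>0}\,\mc P^\circ$. It is enough to work near a point $u\in U$. If $u\in\mc P^\circ$, we take $t=1$.

Otherwise $u/t_1\in\mc P^\circ$ for some $t_1\neq1$. Then $u\neq0$, the affine span of $\mc P$ contains $0$, and $\mc P^\circ$ is open in $V$. For $t$ strictly between $1$ and $t_1$, we can write $u/t=u_{\theta_t}$. When $t\ra1$ one has $\|\theta_t\|\ra\infty$, because $u\notin\mc P^\circ$. Along a sequence, $\theta_t/\|\theta_t\|$ has a limit $\omega$. By convexity, one has for all $\theta$
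$$
(\theta_t-\theta)(u_\theta)\;\leq\;\log\La(\theta_t)-\log\La(\theta)\;\leq\;(\theta_t-\theta)(u/t).
$$
The vectors $u_\theta$ are dense in $\mc P$. Dividing by $\|\theta_t\|$, we get
$$
\log\La(\theta_t)/\|\theta_t\|\;\longrightarrow\;\omega(u)=\max\nolimits_{\mc P}\omega .
$$
Since $u/t_1$ is interior, $\omega(u)/t_1<\omega(u)$. So $\omega(u)$ is non-zero and has the sign of $t_1-1$. Hence, for some $t$, one has $(t-1)\log\La(\theta_t)>0$. With the same $t$, this inequality persists near $u$.
\end{proof}

\subsection{The block estimate}
\bq
We fix a subspace $E$ with a gap and a compact set $U\subset\mc P\cap\mc C^\circ$, and we split $\mu^{*\ell}$ into finitely many pieces.
\eq

Identify $V$ with $\m R^d$. Choose a smooth function $\kappa\geq0$, supported in the ball of center $0$ and radius $r_0$, with $\sum_{v\in\m Z^d}\kappa(\cdot-v)=1$. We define a partition of unity on $G$ by
$$
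\kappa_v(g):=\kappa(\pi(g)-v)\,{\bf 1}_{B(\ell^2)}(g)\ \ \mbox{for $v\in\m Z^d$},\qquad\kappa_\infty:={\bf 1}_{G\smallsetminus B(\ell^2)},
$$
and we set $\be_v:=\kappa_v\,\mu^{*\ell}$. The {\it labels} are the $v\in\m Z^d\cup\{\infty\}$ with $\be_v\neq0$. Their number is $O(\ell^{2d})$. A label is {\it good} if it is at distance at most $r_0$ from $\ell U$. We also set
$$
G_v:=\{g\in B(\ell^2)\mid\|\pi(g)-v\|\leq\ell^{2/3}\}\ \ \mbox{for $v\in\m Z^d$},\qquad G_\infty:=\{e\}.
$$

\begin{Prop}\label{problo}
There is $c>0$ such that, for $\ell$ large, one can associate to each label $v$ an integer $\ell_v\geq0$ and a non-zero positive measure $\be'_v\leq\mu^{*\ell_v}$ carried by $G_v$, in such a way that
$$
\|\be_v\|_E\leq\|\be'_v\|\ \ \mbox{for all $v$,}\qquad\|\be_v\|_E\leq e^{-c\ell}\,\|\be'_v\|\ \ \mbox{for $v$ good.}
$$
\end{Prop}

\begin{proof}[Proof of Proposition \ref{problo}]
For $\ell$ large one has $\|\be_\infty\|\leq e^{-\ell^2}M(1)^\ell\leq1$, and we take $\be'_\infty=\de_e$. If $v\in\m Z^d$ is not good, we take $\be'_v=\be_v$.

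Let $v$ be good. Choose $u\in U$ with $\|v-\ell u\|\leq r_0$, and choose $(\theta,t)$ by Lemma \ref{lemtilt}. The estimates below are uniform in $v$. Let $\ell_v:=\lceil t\ell\rceil$ and let $\be'_v$ be the restriction of $\mu^{*\ell_v}$ to $G_v$. Under $\mu_\theta^{*\ell_v}$, the vector $\pi(g)$ has mean $v+O(1)$ and variance $O(\ell)$, and $|g|$ has mean $O(\ell)$. Hence $\mu_\theta^{*\ell_v}(G_v)\geq1/2$ for $\ell$ large. Since $\La(\theta)^t\geq\La(\theta)$, this gives
\begin{equation}\label{eqlow}
\|\be'_v\|\;\geq\;\La(\theta)^\ell\,e^{-\theta(v)}\,e^{-O(\ell^{2/3})} .
\end{equation}

On the other hand, one has
$$
\kappa(\pi(\cdot)-v)\,\mu^{*\ell}\;=\;\La(\theta)^\ell\,e^{-\theta(v)}\;(\kappa e^{-\theta})(\pi(\cdot)-v)\;\mu_\theta^{*\ell}.
$$
The Fourier transforms of the functions $\kappa e^{-\theta}$ are bounded in $L^1$. By Fourier inversion and Lemma \ref{lemgap}, we get
$$
\|\be_v\|_E\;\leq\;\La(\theta)^\ell\,e^{-\theta(v)}\,O(e^{-2c\ell})+\|\be_\infty\| .
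$$
The last term is negligible, since $\La(\theta)^\ell e^{-\theta(v)}\geq e^{-O(\ell)}$. We conclude by comparing with \eqref{eqlow}.
\end{proof}

\section{Harmonic measures}\label{chproof}

We now prove Theorem \ref{thmain}. In this chapter, $\nu$ is an element of $\mc E_A$ whose trajectories are not almost all tangential.

\subsection{Vanishing on subspaces with a gap}
\bq
The following proposition takes the place of the ratio limit theorem of \cite{B1}.
\eq

\begin{Prop}\label{provan}
Assume that $E$ has a gap. Let $\ph_1\in E$ and $\ph_2\in C_c(G)$ be such that the continuous function $\psi:=\ph_1*\ph_2$ is $\nu$-integrable. Then $\nu(\psi)=0$.
\end{Prop}

\begin{proof}[Proof of Proposition \ref{provan}]
{\bf First step}: the constants. Take $R$ from Lemma \ref{lemtra}, then $\de$ and $U$ from Lemma \ref{lemgood}, then $c$ from Proposition \ref{problo}. Set $\eps:=c\de/(4A)$ and take $\eta$ from Lemma \ref{lemgeo}. None of them depends on $\ell$. We now fix $\ell$ so large that Lemma \ref{lemgood}, Proposition \ref{problo}, and Lemma \ref{lemtra}.$c$ with $\eta/8$ apply, that $\ell^{2/3}\geq r_0$ and $2\ell^{-1/3}\leq\eta/4$, and that there are at most $e^{c\de\ell/4}$ labels. A last integer $m_0$ will tend to infinity.

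For a word $w=(v_1,\ldots,v_m)$ in the labels, we write $n:=m\ell$ and
$$
\textstyle\be_w:=\be_{v_m}*\cdots*\be_{v_1},\quad\be'_w:=\be'_{v_m}*\cdots*\be'_{v_1},\quad\kappa_w:=\prod_i\kappa_{v_i}(x_i).
$$
We view $\kappa_w$ as a function of the trajectory.

{\bf Second step}: stopping. Let $T$ be the set of words of length $m\geq m_0$ with at least $\de m$ good labels, none of whose proper prefixes has these two properties. Given a trajectory, draw labels $v_i$ independently, with probabilities $\kappa_{v_i}(x_i)$. If $\pi(x_i)/\ell\in U$, the label $v_i$ is good. By Lemma \ref{lemgood}, the sequence of labels has exactly one prefix in $T$. This means that
\begin{equation}\label{eqstop}
\textstyle\sum_{w\in T}\kappa_w=1\quad\mbox{almost surely.}
\end{equation}
We integrate against $Q_\psi$, which is defined by linearity, and we get
\begin{equation}\label{eqsum}
\textstyle\nu(\psi)=\sum_{w\in T}\int_G\be_w*\psi\rd\nu .
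\end{equation}
We will split each integral along the compact set
$$
Y_w:=\bigcap_{y_1\in G_{v_1},\ldots,\,y_m\in G_{v_m}}y_m\cdots y_1\,B(2\eps n).
$$

{\bf Third step}: the integral on $Y_w$. The measure $\be'_w$ is bounded by a convolution power of $\mu$. Since $\nu$ is harmonic, one has
$$
\textstyle\|\be'_w\|\,\nu(Y_w)\leq\int\nu(yB(2\eps n))\rd\be'_w(y)\leq\nu(B(2\eps n))\leq e^{2A\eps n}.
$$
For $w\in T$, the Cauchy--Schwarz inequality and Proposition \ref{problo} give
$$
\sup|\be_w*\psi|\leq\|\be_w*\ph_1\|_2\|\ph_2\|_2\leq e^{-c\de n}\|\be'_w\|\,\|\ph_1\|_2\|\ph_2\|_2 .
$$
Hence the integral on $Y_w$ is $O(e^{-c\de n/2})$. There are at most $e^{c\de n/4}$ words of length $m$. The total contribution of these integrals to \eqref{eqsum} is therefore $O(\sum_{m\geq m_0}e^{-c\de\ell m/4})$.

{\bf Fourth step}: the integral outside $Y_w$. Call $(x_1,\ldots,x_m)$ {\it regular} if
$$
\textstyle\sum_i|x_i|\leq Rn\quad{\rm and}\quad\sum_i|x_i|\,{\bf 1}_{\{|x_i|>\ell^2\}}\leq\eta n/8 .
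$$
Assume this, assume that $\kappa_w>0$, and let $y_i\in G_{v_i}$. When $v_i\neq\infty$, both $x_i$ and $y_i$ are in $G_{v_i}$. These indices contribute at most $2\ell^{-1/3}+9\ell^2/m$ to the second sum in \eqref{eqgeo}. When $v_i=\infty$, one has $|x_i|>\ell^2$ and $y_i=e$. These indices contribute at most $\eta/8+(\eta/4)^2$. So, for $m_0$ large, Lemma \ref{lemgeo} applies and gives
$$
x_m\cdots x_1\,B(\eps n)\subset Y_w .
$$
Therefore, outside $Y_w$, the function $(x_m\cdots x_1)\cdot|\psi|$ is bounded by $(x_m\cdots x_1)\cdot\psi'$, where $\psi':=|\psi|\,{\bf 1}_{G\smallsetminus B(\eps\ell m_0)}$. Let $W$ be the set of trajectories for which $(x_1,\ldots,x_m)$ is not regular for some $m\geq m_0$. We have shown that
$$
\textstyle\int_{G\smallsetminus Y_w}|\be_w*\psi|\rd\nu\;\leq\;\int\kappa_w\rd Q_{\psi'}+\int_W\kappa_w\rd Q_{|\psi|}\,.
$$
By \eqref{eqstop}, the sum of these terms over $T$ is at most $\nu(\psi')+Q_{|\psi|}(W)$.

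We let $m_0$ tend to infinity. The bound of the third step tends to $0$. So does $\nu(\psi')$, since $\psi$ is integrable, and so does $Q_{|\psi|}(W)$, by Lemma \ref{lemtra}. Hence $\nu(\psi)=0$.
\end{proof}

\subsection{Invariance under a central subgroup}
\bq
In this section $G$ is nilpotent of step $r\geq2$, and $Z$ is the closure of the last non-trivial term $G^r$ of its lower central series.
\eq

\begin{Lem}\label{lemcen}
The measure $\nu$ is $Z$-invariant.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lemcen}]
Let $\Omega$ be a compact subset of the dual group $\widehat Z$ which does not contain $1$. Let $E_\Omega\subset L^2(G)$ be the corresponding spectral subspace for the action of $Z$. It is $G$-invariant since $Z$ is central. If $\Gamma$ is dense in $G$, then $\Gamma^r$ is dense in $Z$. By compactness, there are $c_1,\ldots,c_p\in\Gamma^r$ such that $\sum_i|\xi(c_i)-1|^2$ has a positive lower bound for $\xi\in\Omega$. Thus $E_\Omega$ has a gap.

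The map $\log$ is a proper morphism from $Z$ to $[\g n,\g n]$. Hence $Z\simeq\m R^p\times\m Z^q\times K$ with $K$ compact. Let $z_1,\ldots,z_{p+q}$ be the non-compact coordinates of $z\in Z$. By Fact \ref{facgeo}, one has
\begin{equation}\label{eqdist}
|z|=O(1+\max\nolimits_i|z_i|^{1/2}).
\end{equation}
This distortion allows us to use test functions with compact spectrum. We take Ingham's classical product
$$
F(t):=\prod_{k\geq1}\Big(\frac{\sin(\tau k^{-4/3}t)}{\tau k^{-4/3}t}\Big)^2 .
$$
It is non-negative and its spectrum lies in an interval of length $O(\tau)$ around $0$. At least $\lfloor|\tau t/2|^{3/4}\rfloor$ of its factors are bounded by $1/4$. By \eqref{eqdist}, the function $f_0(z):=\prod_iF(z_i)$ satisfies $\int_Zf_0(z)e^{A|z|}\rd z<\infty$.

Let $\xi\neq1$ in $\widehat Z$ and let $f:=\xi f_0$. For $\tau$ small, the Fourier transform of $f$ has a compact support which does not contain $1$. Hence, for $\ph\in C_c(G)$, the function $\ph_1:=\int_Zf(z)\,z\cdot\ph\rd z$ belongs to a space $E_\Omega$. By \eqref{eqdom}, $\ph_1*\ph_2$ is $\nu$-integrable for all $\ph_2\in C_c(G)$. Set $\nu_z(\psi):=\nu(z\cdot\psi)$. Proposition \ref{provan} says that the complex Radon measure $\int f(z)\,\nu_z\rd z$ vanishes on all the functions $\ph*\ph_2$. Therefore
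\begin{equation}\label{eqzero}
\textstyle\int_Zf(z)\,\nu_z\rd z=0 .
\end{equation}

Since $z$ is central, $\nu_z$ is an extremal element of $\mc H_A$. If $\nu_z=t\nu$, then $t^k\leq e^{A|z^k|}$ for all $k\in\m Z$ by \eqref{eqdom}, and $t=1$ by \eqref{eqdist}. Thus, if $H\subset Z$ is the stabilizer of $\nu$, the map $z\mapsto\nu_z/\nu_z(\psi_A)$ induces a Borel injection of $Z/H$ in $\mc E_A$. By \eqref{eqzero} and the uniqueness in Fact \ref{faccho}, the image in $Z/H$ of the measure $f(z)\,\nu_z(\psi_A)\rd z$ is zero. The positive function $\nu_z(\psi_A)$ is $H$-invariant, so the image of $f(z)\rd z$ is zero as well.

If $H\neq Z$, we can choose $\xi$ trivial on $H$. We then get $0=\int f\,\overline\xi=\int f_0>0$, a contradiction.
\end{proof}

\subsection{End of the proof}
\bq
It remains to remove a compact semisimple factor and to argue by induction.
\eq

\begin{proof}[Proof of Theorem \ref{thmain}]
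Suppose that $\nu$ is invariant under a closed normal subgroup $Z\subset\overline{[G,G]}$ which is central or compact. Then $\nu$ is the lift of a Radon measure $\overline\nu$ on $G/Z$, harmonic for the image of $\mu$. This measure is extremal, it has at most exponential growth, and its trajectories are the images of those of $\nu$. The space $V$ and the cone $\mc C$ are unchanged. So it is enough to prove the theorem for $\overline\nu$.

When $G$ is nilpotent, Lemma \ref{lemcen} and an induction on the step reduce the theorem to the abelian case, which is Fact \ref{facdeny}.

Let now $G$ be a connected Lie group with a compact normal subgroup $K_0$ such that $G/K_0$ is nilpotent. Let $K$ be the derived group of the identity component of $K_0$. It is compact and perfect. In a connected group, normal tori and finite normal subgroups are central, so $G/K$ is nilpotent. Hence $K=G^r$ for $r$ large, and $\Gamma^r$ is dense in $K$ for every dense subgroup $\Gamma$ of $G$.

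Let $E\subset L^2(G)$ be the isotypic subspace of a non-trivial irreducible representation of $K$, acting on the left. It is $G$-invariant since $G$ is connected. It has a gap, since this finite-dimensional representation has no non-zero $\Gamma^r$-invariant vector. The projection on $E$ preserves $C_c(G)$. By Proposition \ref{provan}, with $\ph_2$ running over an approximate identity, $\nu$ vanishes on $E\cap C_c(G)$. By the Peter--Weyl theorem, the functions $k\mapsto\nu(k\cdot\ph)$, for $\ph\in C_c(G)$, are constant on $K$. Thus $\nu$ is $K$-invariant, and we are back to the nilpotent case.
\end{proof}

\section{Consequences}\label{chcon}

In this chapter we deduce the other results of the introduction.

\subsection{Induced functions}
\bq
We apply Theorem \ref{thmain} to the subgroup generated by the recurrent letters.
\eq

\begin{proof}[Proof of Theorem \ref{thdis}]
The proof of Lemma \ref{lemtra}.$a$ does not use that $\mu$ is adapted. Hence the set $S_0$ of recurrent letters is almost surely constant, and we may assume that almost no trajectory is lacunary. Let $\mu_0$ be the restriction of $\mu$ to $S_0$ and let $G_0$ be the group generated by $S_0$.

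The decreasing limit $h_0:=\lim P_{\mu_0}^nh$ is $\mu_0$-harmonic. Its value at $g$ is the mass of the trajectories from $g$ whose letters are all in $S_0$. Similarly, $P_\mu^nh_0(g)$ is the mass of those whose letters are in $S_0$ after time $n$. Therefore
\begin{equation}\label{eqind}
h=\lim_{n\ra\infty}P_\mu^nh_0 .
\end{equation}

We claim that $h_0$ is extremal for $\mu_0$. Write $h_0=f_1+f_2$ with $f_i\geq0$ and $\mu_0$-harmonic. The increasing limits $\lim P_\mu^nf_i$ are $\mu$-harmonic with sum $h$. So they are equal to $\al_ih$, with $\al_1+\al_2=1$. Applying $P_{\mu_0}^n$ to the inequality $f_i\leq\al_ih$ gives $f_i\leq\al_ih_0$. Summing, we see that $f_i=\al_ih_0$.

In particular $h_0$ is supported on one coset $G_0g_0$, and after a right translation we may assume that $g_0=e$. As a function on $G_0$, it has at most exponential growth. Its trajectories are those of $h$ which stay in $S_0$, so they are not lacunary and all the letters of $S_0$ are recurrent. The image of a word in $S_0$ which contains all these letters is interior to the cone associated to $(G_0,\mu_0)$, and there are finitely many words of a given length. Hence the trajectories of $h_0$ are not tangential. By Theorem \ref{thmain}, $h_0$ is proportional to a harmonic character of $G_0$. By \eqref{eqind}, $h$ is induced.
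\end{proof}

\subsection{When the boundary of the cone has no mass}
\bq
In this case there are no tangential trajectories. For irreducible measures, the growth condition is also automatic.
\eq

\begin{proof}[Proof of Corollary \ref{corbou}]
By Fact \ref{faccho}, it is enough to consider $\nu\in\mc E_A$. Choose $t>0$ with $e^{t/2}>2M(A)$. By dominated convergence, for $\tau>0$ small,
$$
\textstyle\int e^{A|s|+t{\bf 1}_{\{\dep\pi(s)<\tau\}}}\rd\mu(s)\leq2M(A).
$$
By \eqref{eqdom}, the event that at least half of the first $n$ letters have depth less than $\tau$ has measure $O(e^{-tn/2}(2M(A))^n)$. This is summable. Hence almost no trajectory is tangential, and Theorem \ref{thmain} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thirr}]
The cone $\mc C$ contains $\pi(G)$, so $\mc C=V$ and $\partial\mc C$ is empty. By Corollary \ref{corbou}, we only have to bound the growth of a harmonic measure $\nu$.

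Let $\ph$ be a non-zero continuous function with $0\leq\ph\leq{\bf 1}_{B(1)}$. By irreducibility, the open sets $\{\mu^{*n}*\ph>0\}$ cover $G$. Hence ${\bf 1}_{B(2)}$ is bounded by a finite linear combination of the functions $\mu^{*n}*\ph$. Integrating against the right translates of $\nu$, which are harmonic, we get $\nu(B(2)g)\leq C\,\nu(B(1)g)$ for all $g$. Therefore $\nu(B(1)g)\leq C^{|g|}\nu(B(1))$. The ball $B(n)$ is covered by $e^{O(n)}$ sets $B(1)g$ with $|g|\leq n$, so that $\nu(B(n))\leq e^{O(n)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corsta}]
For $\ph\geq0$ continuous with compact support, the function $g\mapsto(g^{-1})_*\si(\ph)$ is continuous and is harmonic for the image of $\mu$ under inversion. By Theorem \ref{thirr}, it is invariant under $[G,G]$. Hence $\si$ is $[G,G]$-invariant, and all the measures $g_*\si$ are stationary. Since $\si=\int s_*\si\rd\mu(s)$ is extremal, $s_*\si$ is proportional to $\si$ for almost all $s$. The elements with this property form a closed subgroup, which must be $G$.
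\end{proof}

\subsection{Connected Lie groups}
\bq
We show that Theorem \ref{thirr} fails on all the other connected Lie groups.
\eq

\begin{proof}[Proof of Theorem \ref{thlie}]
Assume that $G$ is not of nilpotent type, and let $H$ be given by Lemma \ref{lemlie} below. Let $\mu$ have mass $1/2$ and a continuous compactly supported density which is positive at $e$. For a non-zero function $F\geq0$ in $C_c(G/H)$, the potential $u_F:=\sum_nP_\mu^nF$ is a continuous, positive and right $H$-invariant function on $G$.

The inequalities $\mu^{*n}(u_F)\leq u_F(e)$ show that the functions $u_F/u_F(e)$ are bounded in $L^1_{\rm loc}$. Let the support of $F$ go to infinity in $G/H$. On each compact set one eventually has $u_F=P_\mu u_F$, so these functions are locally equicontinuous. A cluster value $h$ is harmonic and right $H$-invariant, with $h(e)=1$. If $h$ were an integral of characters, it would be invariant under $H\,[G,G]=G$. This is impossible, since the constants are not harmonic.
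\end{proof}

\begin{Lem}\label{lemlie}
A connected Lie group $G$ which is not of nilpotent type has a closed subgroup $H$ such that $G/H$ is not compact and $H\,[G,G]=G$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lemlie}]
By induction, we may assume that all the quotients of $G$ of smaller dimension are of nilpotent type. Then $G$ has no compact normal subgroup of positive dimension. If $G$ is semisimple, we take $H=\{e\}$. Otherwise $G$ has a non-trivial closed normal vector subgroup $W$, which we choose irreducible. One has $\g g/\g w=\g k\oplus\g n$, with $\g k$ compact semisimple and $\g n$ nilpotent.

If $\g w$ were central, the derived algebra of the preimage of $\g k$ would be a compact semisimple ideal. It would be zero, and $\g g$ would be nilpotent. So $\g w$ is a non-trivial irreducible module, and one of the ideals $\g k$, $\g n$ has no invariant vector in $\g w\smallsetminus\{0\}$. By the vanishing theorems of Whitehead and of Dixmier \cite{Di}, the cohomology of this ideal with values in $\g w$ is zero. The Hochschild--Serre spectral sequence gives $H^2(\g g/\g w,\g w)=0$. Hence $\g g=\g h\oplus\g w$ for a subalgebra $\g h$. Its normalizer $H$ is closed, with $HW=G$ and $H\cap W=\{e\}$. Thus $G/H\simeq W$, and $W=[G,W]$ lies in $[G,G]$.
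\end{proof}

\section{Three counterexamples}\label{chex}

We show that the two exceptions in Theorem \ref{thdis} and the moment condition in Theorem \ref{thirr} cannot be removed. In the first two sections, $G$ is a three-step nilpotent group generated by two polynomial maps $a$, $b$ of $\m Z^k$, and $\mu=\de_a+\de_b$. A function $F$ on $\m Z^k$ with $F=F\circ a+F\circ b$ gives the harmonic function $h(g):=F(g(0))$.

\subsection{Superexponential growth}\label{secosc}
\bq
We construct an extremal function which is not induced and whose trajectories are not lacunary.
\eq

Let $a$ and $b$ be the maps $(t,y,z)\mapsto(t+1,y\pm1,z+y^2)$. The matrix $2^{-(y^2+y'^2)/2}\,{\bf 1}_{\{|y-y'|=1\}}$ defines a compact symmetric operator on $\ell^2(\m Z)$. Let $u>0$ be its Perron eigenvector, with eigenvalue $\la$. The function
$$
F(t,y,z):=\la^{-t}\,2^{-z-y^2/2}\,u(y)
$$
satisfies $F=F\circ a+F\circ b$. Along the trajectories of $h$, the coordinate $y$ is an irreducible Markov chain on $\m Z$ with finite reversible measure $u^2$. So it goes through $0,1,0$ with positive frequency. Hence the trajectories are not lacunary. They do not end with independent letters of a fixed law either, so $h$ is not induced.

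Let $h'$ be harmonic with $0\leq h'\leq h$. Along the trajectories, $h'/h$ is a bounded martingale, and we claim that it is constant. Permuting finitely many excursions of $y$ from its starting point changes $t$, $y$, $z$ by nothing. It does not change the later positions in $G$ either, since an element of $G$ acts by $(t,y,z)\mapsto(t+n,y+k,z+q(y))$ for a polynomial $q$, and the elements with $k=0$ commute. The excursions are independent and identically distributed, so the limit of the martingale is constant by the Hewitt--Savage law. Thus $h'/h$ is invariant under $a$ and $b$, and $h$ is extremal.

\subsection{Lacunary trajectories}\label{seclac}
\bq
We construct an extremal function with at most exponential growth and with lacunary trajectories. The use of a very sparse word is modelled on Benoist's counterexample in \cite{B2}.
\eq

For $t\in\m Z$, set $\gamma(t):=(1,t,t^2)$. On $\m Z\times\m Z^3$, let
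$$
a(t,p):=(t+1,p)\quad{\rm and}\quad b(t,p):=(t,p+\gamma(t)).
$$
Let $T$ be the set of the integers $t_j:=2^{5^j}$, $j\geq1$. Let $F(t,p)$ be the number of multisets $X$ of integers $x\geq t$ which differ from $T$ by finitely many elements and satisfy, after cancelling the common terms,
$$
\textstyle p+\sum_{x\in X}\gamma(x)=\sum_{x\in T}\gamma(x).
$$
Splitting according to whether $t$ belongs to $X$, we get $F=F\circ a+F\circ b$. Moreover $F(0)\geq1$.

\begin{Lem}\label{lemlac}
One has $h(g)\leq e^{O(1+|g|)}$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lemlac}]
Let $N:=1+|g|$ and $(t,p):=g(0)$. Then $|t|\leq N$, and the coordinates of $p$ are bounded by $N$, $N^2$, $N^3$. Write $X=X'\cup\{t_j\mid j>J\}$ with $X'$ finite and $J\geq0$ minimal, so that $t_J\notin X'$ if $J\geq1$. Set
$$
\textstyle\tau:=t_J+N\ \ (\tau:=0\mbox{ if }J=0),\qquad D:=N^2+\sum_{j<J}(t_j+N).
$$
The non-negative integers $y=x+N$, for $x\in X'$, satisfy
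$$
\textstyle\sum y=\tau+O(D)\quad{\rm and}\quad\sum y^2=\tau^2+O(D^2).
$$
If $\tau/D$ is large, the largest one $y_*$ is at least $\sum y^2/\sum y=\tau-O(D)$. The others then have sum $O(D)$, so $y_*^2=\tau^2+O(D^2)$. Since $y_*\neq\tau$, this forces $\tau=O(D^2)$. If $\tau/D$ is bounded, it is also true that $\tau=O(D^2)$ and that the integers $y$ other than $y_*$ have sum $O(D)$.

Since $D=O(N^2+\tau^{1/5})$, we get $\tau=O(N^4)$ and $D=O(N^2)$. The cardinality and the sum of $X'$ are determined by $J$. So $X$ is determined by $J=O(N)$ and by a partition of an integer of size $O(N^2)$. There are $e^{O(N)}$ such partitions.
\end{proof}

The trajectories of $h$ from $g$ are the words which have one letter $b$ at time $t=x$ for each $x$ in one of these multisets $X$. They are all lacunary. By Fact \ref{faccho} and Lemma \ref{lemlac}, almost every extremal component of $h$ has at most exponential growth and lacunary trajectories.

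\subsection{One exponential moment}
\bq
Here $G=H_3(\m R)$ and $V=\m R^2$. On this group, the bounded harmonic functions of every adapted probability measure are constant \cite{Gu}.
\eq

\begin{Prop}\label{promom}
For every $A>0$, there is an irreducible probability measure $\mu$ on $H_3(\m R)$, with $\int e^{A|s|}\rd\mu(s)<\infty$, which has a non-zero atomic harmonic Radon measure.
\end{Prop}

\begin{proof}[Proof of Proposition \ref{promom}]
Fix a large number $\la$ and a sequence $\la_1>\la_2>\cdots>\la$. Let $\mu_0$ be an atomic measure whose atoms form a dense subset of $B(1)$ and have $\m Q$-independent images in $V$, with $\int e^{\la_1\|\pi\|}\rd\mu_0\leq1/4$. We will set $\mu_n:=\mu_{n-1}+p_n\de_{a_n}$ and $\mu:=\lim\mu_n$, where
$$
a_n:=\exp(T_nY_n),\qquad p_n:=e^{-\la_{2n}T_n}.
$$
A word $w$ in the atoms has a product $g_w$ and a weight $\mu(w)$. The unit vector $Y_n\in\g m_1$ has a positive first coordinate, and is not parallel to any of the countably many vectors $\pi(g_w)\neq0$, where $w$ is a non-empty word in the atoms of $\mu_{n-1}$. We write
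$$
g_n:=a_n\cdots a_1,\qquad q_n:=p_1\cdots p_n,\qquad\eps_n:=2^{-n}q_{n-1}.
$$
We choose $T_n$ so that $\pi(a_n)$ is $\m Q$-independent from the images of the previous atoms, and so large that $|g_n|>n$, that $p_n\leq\eps_n$ and that $p_ne^{\la_{2n+1}T_n}\leq2^{-n-2}$. Then $\int e^{\la_{2n-1}\|\pi\|}\rd\mu_{n-1}\leq1/2$ for all $n$, and the total weight of all the words is at most $2$. Two more conditions on $T_n$ appear below.

Consider the words $w$ with $g_w\in a_ng_{n-1}B(n)$ whose leftmost letter is not $a_n$. They are of three kinds.

{\bf First kind}: $w$ uses only atoms of $\mu_{n-1}$. Then $\|\pi(g_w)\|\geq T_n-C_n$, where $C_n$ does not depend on $T_n$. These words have weight at most $2e^{-\la_{2n-1}(T_n-C_n)}$, which is less than $\eps_np_n$ for $T_n$ large.

{\bf Second kind}: $w=w'a_nw''$, where $w'$ and $w''$ use only atoms of $\mu_{n-1}$ and $w'$ is not empty. Then $(a_n^{-1}g_{w'}a_n)\,g_{w''}$ lies in $g_{n-1}B(n)$. By the choice of $Y_n$, for each pair $(w',w'')$ this fails when $T_n$ is large. By dominated convergence, these words have weight at most $\eps_np_n$ for $T_n$ large.

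{\bf Third kind}: $w$ contains $a_n$ twice, or contains $a_k$ with $k>n$. These words have weight at most $8p_n^2+4\sum_{k>n}p_k\leq12\,\eps_np_n$.

Now let
$$
\textstyle\nu_n:=q_n^{-1}\sum_w\mu(w)\,\de_{g_w^{-1}g_n}\,.
$$
The words with leftmost letter $a_n$ contribute exactly $\nu_{n-1}$. So the sequence $\nu_n$ is increasing, and $(\nu_n-\nu_{n-1})(B(n))\leq14\cdot2^{-n}$. Its limit $\nu$ is an atomic Radon measure. One has $\nu_n(X)=\int\nu_n(sX)\rd\mu(s)$ as soon as $g_n\notin X$. Hence $\nu$ is $\mu$-harmonic.

It remains to normalize $\mu$. Let $\pi_1$ be the first coordinate of $\pi$. The character $\chi=e^{-t\pi_1}$ satisfies $\chi(a_n)\leq1$ for $t\geq0$, and $\mu(\chi)=1$ for some $t>0$. The probability measure $\chi\mu$ is irreducible, and $\chi^{-1}\nu$ is harmonic for it. Since $|a_n|=O(1+T_n)$, it has the required moment if $\la$ is large.
\end{proof}

\end{document}
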